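# The Wulff problem for level sets of the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite clusters in level-set percolation of the Gaussian free field on $\mathbb Z^d$, $d\ge3$, at any non-critical level $h$. We determine the leading constant in the tail of the cluster volume and show that it depends only on $|h-h_*|$. A large finite cluster is asymptotically a Euclidean ball with a radial density profile. For $d=3$, the tail of the cluster capacity has exact rate $(h-h_*)^2/2$. We also find the asymptotic size of the largest non-giant cluster on the torus.

## 1. Introduction

Let $\varphi$ be the centred Gaussian field on $\mathbb Z^d$, $d\geq 3$, whose covariance is the Green function $g$ of simple random walk. Let $\mathcal C^h$ be the cluster of the origin in $\{\varphi\ge h\}$, let $\theta(h)=\mathbb P(|\mathcal C^h|=\infty)$, and let $h_*$ be the critical level. Throughout,
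$$h\ne h_*,\qquad a=|h-h_*|,\qquad p=\frac{d-2}{d},\qquad E_n=\{n\le|\mathcal C^h|<\infty\}.$$

### Previous results

Duminil-Copin, Goswami, Rodriguez and Severo [DGRS] proved that the phase transition is sharp. Goswami, Rodriguez and Severo [GRS] found the tail of the cluster radius, with the exact constant when $d=3$.

Panagiotis and Severo [PS] proved that the capacity of a finite cluster has an exponential tail, and deduced $\mathbb P(E_n)\le e^{-cn^p}$. They left open the problem of finding the optimal constants. Drewitz, Prévost and Rodriguez [DPR] proved $\mathbb P(E_n)\ge e^{-Cn^p}$ for $h>h_*$. To my knowledge these are the best bounds available, and even the existence of a limiting constant was unknown.

Sharp constants are known for disconnecting a prescribed set [S1, N, NS, CN]; see [CMN] for more general fields. They are also known for making a macroscopic hole in a box when $h<h_*$, where the optimal hole is a ball [S2]. Those events do not count the sites of a cluster, and they are confined to a box of the relevant size.

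On the torus of side $R$, subcritical clusters are known to have size $o(\log^\lambda R)$ for every $\lambda>d$ [A, DGRS]. Finding the size of the second largest supercritical cluster is proposed as a problem in [DGRS, §1.2].

### New results

Put $\Theta(t)=\theta(h_*-t)$ and $q=2d/(d-2)$. On $\mathcal D=\{u\in L^q(\mathbb R^d):\nabla u\in L^2\}$ define
$$I(u)=\frac1{4d}\int|\nabla u|^2,\qquad V_a(u)=\int\Theta(u-a),\qquad J(a)=\inf\{I(u):V_a(u)\ge1\}.$$

**Theorem 1 (volume).** For all $d\ge3$ and $h\ne h_*$,
$$\lim_{n\to\infty}n^{-p}\log\mathbb P(E_n)=-J(|h-h_*|)\in(-\infty,0).$$

In particular, the rate is exactly symmetric about $h_*$.

Let $B(x,r)$ be the lattice sup-norm ball and $A_rf(x)$ the average of $f$ over it. Put $N=n^{1/d}$ and $L=\lceil N^{1/(10d)}\rceil$. The local density of a set $Y\subset\mathbb Z^d$ is $\rho_Y=A_L1_Y$. Write $[f]_N(y)=f(\lfloor Ny\rfloor)$ for $y\in\mathbb R^d$. Finally, let
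$$\Phi(u)=u\quad\text{if }h>h_*,\qquad \Phi(u)=|u-a|-a\quad\text{if }h<h_*.$$

**Theorem 2 (shape and entropic repulsion).**

(i) The infimum $J(a)$ is attained. Every minimiser $u$ is radial and nonincreasing about some centre $z$, and $V_a(u)=1$. The set $\{u\ge a\}$ is a ball of radius $r_u>0$, outside which $u(y)=a(r_u/|y-z|)^{d-2}$.

(ii) For every $\delta>0$ there is $c>0$ such that the following holds for large $n$. Given $E_n$, with probability at least $1-e^{-cn^p}$ there is a minimiser $u$, with centre $z$, such that
$$\int_{\mathbb R^d}\big|[\rho_{\mathcal C^h}]_N-\Theta(u-a)\big|+\int_{|y-z|\le1/\delta}\big|[A_L\varphi]_N-\Phi(u)\big|<\delta.\tag{1.1}$$

For finite $Z\subset\mathbb Z^d$ and $x\in Z$, let $\mu_Z(x)$ be the probability that the walk from $x$ never returns to $Z$. Let $\operatorname{cap}Z=\sum_{x\in Z}\mu_Z(x)$, and let $\overline Z$ be $Z$ together with its neighbours.

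**Theorem 3 (capacity).** For $d=3$ and $h\neq h_*$,
$$\lim_{N\to\infty}\frac1N\log\mathbb P\big(|\mathcal C^h|<\infty,\ \operatorname{cap}\mathcal C^h\ge N\big)=-\frac{(h-h_*)^2}2.$$
The same holds for $\operatorname{cap}\overline{\mathcal C^h}$.

**Theorem 4 (torus).** Consider the level set above $h$ of the zero-average free field on $(\mathbb Z/R\mathbb Z)^d$, $d\ge3$. Let $M_R$ be the size of its largest cluster if $h>h_*$, and of its second largest if $h<h_*$. Then, in probability,
$$\frac{M_R}{(\log R)^{d/(d-2)}}\longrightarrow\Big(\frac d{J(|h-h_*|)}\Big)^{d/(d-2)}.$$

We do not assume $\theta(h_*)=0$. We do not prove that the minimiser is unique up to translation, and we do not determine the capacity constant for $d\ge4$.

### Method

The strategy comes from Chiarini and Nitzschner [CN]. A rare percolation event is produced by a macroscopic shift of the field, and Gaussian concentration bounds its probability by the Dirichlet energy of that shift. A porous interface costs as much as a solid one ("solidification", [NS]). Stability of the energy then pins the conditioned field.

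Here the interface is neither prescribed nor confined, so we implement the strategy differently. The Gaussian isoperimetric inequality writes the field as a typical field plus a shift of controlled energy, which replaces the enumeration of interfaces. (This inequality was used for decoupling in [M].) When $h<h_*$, we reflect the shift across the boundary of the cluster and seal the holes in that boundary with a short solidification lemma. The result is the same variational problem as for $h>h_*$. Variational problems involving a percolation function appear earlier in Sznitman's work on random interlacements [S3].

## 2. Tools

Constants $c,C$ may depend on fixed parameters, but not on $N$ or on scales derived from it. Lattice diameters and distances use the sup-norm.

### Percolation inputs

At level $\alpha$, let $\mathrm{Exist}(r)$ be the event that $\{\varphi\ge\alpha\}\cap B(0,r)$ has a component of diameter at least $r/5$. Let $\mathrm{Unique}(r)$ be the event that any two of its components of diameter at least $r/10$ are connected in $\{\varphi\ge\alpha\}\cap B(0,2r)$.

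**(P1)** [DGRS, Theorem 1.1 and Corollary 1.2]. For each $\gamma>0$ there is $c>0$ such that the following holds for large $r$. For all $\alpha\le h_*-\gamma$, each of these two events fails with probability at most $e^{-r^c}$. Whenever $|\alpha-h_*|\ge\gamma$, we have $\mathbb P(r\le\operatorname{diam}\mathcal C^\alpha<\infty)\le e^{-r^c}$.

**(P2)** [PS, Corollary 1.2 and Theorem 1.3]. The function $\theta$ is continuous away from $h_*$, and $\mathbb P(|\mathcal C^h|<\infty,\ \operatorname{cap}\overline{\mathcal C^h}\ge s)\le Ce^{-cs}$.

The function $\Theta$ is nondecreasing, zero on $(-\infty,0)$ and positive on $(0,\infty)$. It is upper semicontinuous, being a decreasing limit of continuous one-arm probabilities. It tends to $1$ at infinity, because the origin can be joined to an infinite cluster by a finite path, on which $\varphi$ is bounded below. By (P2), $\Theta$ is therefore uniformly continuous on $[0,\infty)$.

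### Gaussian inputs

Let $\mathcal E(f)=\frac1{2d}\sum_e|\nabla_ef|^2$, summed over unoriented edges. The Cameron–Martin space of $\varphi$ is $H=\{f\in\ell^q:\mathcal E(f)<\infty\}$, with squared norm $\mathcal E$. Let $\Omega$ be an event with $\mathbb P(\Omega)\ge1/2$.

**(G1)** Suppose that $\omega\in\Omega$, $f\in H$ and $\omega+f\in E$ together imply $\mathcal E(f)\ge s$. Then $\mathbb P(E)\le e^{-s/2}$.

**(G2)** For $f\in H$, $\mathbb P(\Omega+f)\ge\frac14\exp\{-\frac12\mathcal E(f)-2\mathcal E(f)^{1/2}\}$.

The first follows from the Gaussian isoperimetric inequality [B]. For the second, the Cameron–Martin formula gives $\mathbb P(\Omega+f)=\mathbb E[1_\Omega e^{-\xi-\mathcal E(f)/2}]$, with $\xi$ centred of variance $\mathcal E(f)$. Now apply Chebyshev's inequality.

### Energy estimates

We have $\operatorname{cap}Z=\min\{\mathcal E(f):f\in H,\ f\ge1\text{ on }Z\}$. The minimum is attained by the hitting probability $e_Z=\sum_yg(\cdot,y)\mu_Z(y)$. See [La] for the standard random walk estimates used below.

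Let $f^N(y)$ be the multilinear interpolation of $f$, evaluated at $Ny$. For $f\in H$ and integers $r\ge1$,
$$\sum|f|^q\le C\mathcal E(f)^{1/p},\tag{2.1}$$
$$\#\{x:\operatorname{osc}_{B(x,r)}f>\eta\}\le Cr^{d+1}\eta^{-2}\mathcal E(f),\tag{2.2}$$
$$\mathcal E(A_rf)\le\mathcal E(f),\qquad\sum|A_rf-f|^2\le Cr^2\mathcal E(f),\tag{2.3}$$
$$I(f^N)\le\tfrac12N^{2-d}\mathcal E(f),\qquad\|f^N-[f]_N\|_2^2\le CN^{-d}\mathcal E(f).\tag{2.4}$$

Here (2.1) is Sobolev's inequality. For (2.2), Cauchy–Schwarz along a path shows that each box counted carries energy at least $c\eta^2/r$, and each edge lies in at most $Cr^d$ boxes. The bounds (2.3) and (2.4) follow from Jensen's inequality and telescoping. For the constant in (2.4), note that on a unit cube each partial derivative of the interpolation is a convex combination of $2^{d-1}$ edge differences. Each weight has integral $2^{1-d}$, and each edge belongs to $2^{d-1}$ cubes.

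## 3. The variational problem

Sobolev's inequality gives $V_a(u)\le|\{u\ge a\}|\le Ca^{-q}I(u)^{1/p}$, so $J(a)>0$. A dilated bump function shows $J(a)<\infty$. By dilation,
$$V_a(u)\le\big(I(u)/J(a)\big)^{1/p}\qquad(u\in\mathcal D).\tag{3.1}$$
For $0<a'<a$ we have $V_a(au/a')\ge V_{a'}(u)$. Hence $J(a')\le J(a)\le(a/a')^2J(a')$, and $J$ is continuous.

The next lemma is a concentration-compactness argument in the manner of Lieb and Lions.

**Lemma 5.** Suppose $u_k\in\mathcal D$, $\rho_k\ge0$ and $\eta_k\to0$ satisfy
$$\limsup I(u_k)\le J(a),\qquad\int\rho_k\ge1,\qquad\int\big(\rho_k-\Theta(u_k-a+\eta_k)\big)_+\to0.$$
After translating each pair $(u_k,\rho_k)$ and passing to a subsequence, there is a minimiser $u$ with $I(u_k-u)\to0$ and $\rho_k\to\Theta(u-a)$ in $L^1$.

*Proof.* The functions $(u_k-a/2)_+$ are bounded in $H^1$. For large $k$ they exceed $a/4$ on a set of measure at least $1/2$. By Lieb's lemma [LL, Theorem 8.10], a subsequence of suitable translates has a nonzero weak limit.

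We may therefore assume that $u_k\to u\ne0$ weakly in $\mathcal D$ and almost everywhere, and that $I(u_k-u)\to\lambda$. Weak convergence gives
$$I(u)+\lambda\le J(a).\tag{3.2}$$

Fix $\eta\in(0,a/2)$. The set $U=\{u>\eta\}$ has finite measure. By upper semicontinuity and bounded convergence,
$$\int_U\big(\Theta(u_k-a+\eta_k)-\Theta(u-a)\big)_+\to0.$$
Off $U$, for large $k$, we have $\Theta(u_k-a+\eta_k)\le\Theta(u_k-u-(a-2\eta))$. Apply (3.1) to $u_k-u$ with parameter $a-2\eta$, and let $\eta\to0$. This gives
$$\limsup\int\big(\rho_k-\Theta(u-a)\big)_+\le(\lambda/J(a))^{1/p}.\tag{3.3}$$
Consequently
$$1\le V_a(u)+(\lambda/J(a))^{1/p}\le(I(u)/J(a))^{1/p}+(\lambda/J(a))^{1/p}.$$
Since $1/p>1$ and $I(u)>0$, (3.2) forces $\lambda=0$, $I(u)=J(a)$ and $V_a(u)=1$. The $L^1$ convergence follows from (3.3) and $\int\rho_k\ge1$. ∎

**Proof of Theorem 2(i).** For existence, apply Lemma 5 to a minimising sequence, with $\rho_k=\Theta(u_k-a)$ and $\eta_k=0$.

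Let $u$ be a minimiser. Then $V_a(u)=1$ by (3.1), and $u\ge0$ by comparison with $u_+$. By the Pólya–Szegő inequality, its symmetric decreasing rearrangement $u^*(y)=U(|y|)$ is also a minimiser.

Adding a nonnegative test function preserves the constraint, so $-\Delta u^*\ge0$. Thus $-r^{d-1}U'(r)$ is nonnegative and nondecreasing. It follows that $\nabla u^*\ne0$ almost everywhere on $\{0<u^*<\sup u^*\}$. Under this condition, the Brothers–Ziemer theorem states that equality in the Pólya–Szegő inequality forces $u$ to be a translate of $u^*$ ([BZ]; see [BF] for functions vanishing at infinity).

Finally, values below $a$ do not contribute to $V_a$. Dirichlet's principle therefore gives the stated formula outside the ball $\{u\ge a\}$. ∎

## 4. Typical fields

For a configuration $\omega$, let $O_t=\{\omega\ge h_*-t\}$, and let $\mathcal K_t$ be the union of its infinite clusters. For an integer $T\geq1$, put $\varepsilon=1/T$ and $\mathcal T=\{\varepsilon,2\varepsilon,\dots,T\}$. Let $\Omega_N$ be the event that, for all $x\in B(0,N^{d+2})$ and $t\in\mathcal T$:

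- **(T1)** $|\rho_{\mathcal K_t}(x)-\Theta(t)|\le\varepsilon$, $\rho_{\mathcal K_t}(x)>0$ and $|A_L\omega(x)|\le\varepsilon$.
- **(T2)** The cluster of $x$ in $O_t$ is infinite or has diameter less than $L$. Its cluster in $O_{-\varepsilon}$ has diameter less than $L$.
- **(T3)** Any two sites of $\mathcal K_t\cap B(x,2L)$ are connected in $O_t\cap B(x,8L)$.

**Lemma 6.** For fixed $T$, $\mathbb P(\Omega_N)\to1$.

*Proof.* Since $L$ is a power of $N$, it suffices to show that each condition fails at a given $x$ with probability decaying faster than any power of $L$. For (T2) and (T3) this follows from (P1), using $\mathrm{Unique}(4L)$ for (T3). The Gaussian variable $A_L\varphi(x)$ has variance $O(L^{2-d})$, which handles the last part of (T1).

It remains to bound $\mathbb P(|\rho_{\mathcal K_t}(0)-\Theta(t)|>\zeta)$ for fixed $t,\zeta>0$. Let $r=\lceil L^{1/3}\rceil$, and let $\pi_t$ be the fraction of sites of $B(0,L)$ that are connected in $O_t$ to distance $r$. By (P1), $\pi_t=\rho_{\mathcal K_t}(0)$ except with stretched exponentially small probability. By the ergodic theorem, $\pi_t\to\Theta(t)$ in probability.

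Choose $\eta\in(0,t)$ with $|\Theta(t\pm\eta)-\Theta(t)|<\zeta/2$. For large $L$, the event $\Omega'$ that both $|\pi_{t\pm\eta}-\Theta(t)|\le\zeta/2$ has probability at least $1/2$.

If $\mathcal E(f)\le\sqrt L$, then by (2.1) we have $|f|>\eta$ at no more than $CL^{3/2}$ sites. Their $r$-neighbourhood has $O(L^{3/2+d/3})=o(L^d)$ sites. Hence
$$\pi_{t-\eta}(\omega)-o(1)\le\pi_t(\omega+f)\le\pi_{t+\eta}(\omega)+o(1).$$
Applying (G1) with $\Omega'$ gives $\mathbb P(|\pi_t-\Theta(t)|>\zeta)\le e^{-\sqrt L/2}$ for large $L$. ∎

From now on, let $T=T_N\to\infty$ so slowly that $T\le\log N$ and still $\mathbb P(\Omega_N)\to1$.

Given $\omega\in\Omega_N$ and $f\in H$, put
$$w=f+h_*-h,\qquad O=\{\omega+f\ge h\}=\{\omega\ge h_*-w\}.$$
Call $x$ *smooth* if $\operatorname{osc}_{B(x,8L)}f\le\varepsilon$, and *rough* otherwise. Call a cluster of $O$ *long* if its diameter is at least $2L$.

**Lemma 7.** Let $x\in B(0,N^{d+1})$ be smooth, and let $Y$ be the union of the long clusters. The following hold, with errors uniform in $x$, $\omega$ and $f$.

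(a) $\rho_Y(x)\le\Theta(w(x)+3\varepsilon)+o(1)$. If $w(x)\le-2\varepsilon$, then $\rho_Y(x)=0$.

(b) If $w(x)\ge2\varepsilon$, then $\mathcal K_\varepsilon\cap B(x,2L)$ lies in a single long cluster $\mathcal G_x$, and $\rho_{\mathcal G_x}(x)\ge\Theta(w(x))-o(1)$. Every other long cluster has local density $o(1)$ at $x$.

*Proof.* (a) Every site of $Y\cap B(x,L)$ is connected to distance $L$ inside $O\cap B(x,2L)\subset O_{w(x)+\varepsilon}$. By (T2), no such site exists if $w(x)\le-2\varepsilon$.

If $-\varepsilon<w(x)+\varepsilon\le T$, choose $t\in\mathcal T\cap[w(x)+\varepsilon,w(x)+3\varepsilon]$. Then $Y\cap B(x,L)\subset\mathcal K_t$ by (T2), and (T1) gives the bound. If $w(x)+\varepsilon>T$, use $\Theta(T)\to1$.

(b) Let $t$ be the largest element of $\mathcal T$ not exceeding $w(x)-\varepsilon$. Then $O_t\cap B(x,8L)\subset O$. By (T3), $\mathcal K_t\cap B(x,2L)$ lies in one cluster of $O$, and this cluster is long. By (T1), its local density at $x$ is at least $\Theta(t)-\varepsilon=\Theta(w(x))-o(1)$. Subtracting this from the bound in (a), and using uniform continuity of $\Theta$ on $[0,\infty)$, proves the last claim. ∎

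## 5. The lower bound

**Lemma 8.** Let $u\in C_c^\infty(\mathbb R^d)$ be radial and nonincreasing, and let $\kappa>0$. Suppose that $D=\{u\ge a+3\kappa\}$ is a ball of positive radius. There is $R_0$ such that, with probability at least $\exp\{-(I(u)+o(1))N^{d-2}\}$, the set $\{\varphi\ge h\}$ has a cluster $\mathcal C'\subset B(0,R_0N)$ satisfying
$$\rho_{\mathcal C'}(x)\ge\Theta(u(x/N)-a-2\kappa)-o(1)>0\qquad(x\in ND\cap\mathbb Z^d).$$

*Proof.* Take $f(x)=u(x/N)$ if $h>h_*$, and
$$f(x)=|u(x/N)-a-\kappa|-a-\kappa\qquad\text{if }h<h_*.$$
In both cases $f$ has finite support and $\frac12N^{2-d}\mathcal E(f)\le I(u)+o(1)$. By (G2), it suffices to find $\mathcal C'$ in $O$ for every $\omega\in\Omega_N$.

For large $N$ all sites are smooth, and $w(x)\ge u(x/N)-a-2\kappa\ge\kappa$ on $ND$. If $x,y\in ND$ are neighbours, then $\mathcal G_x$ and $\mathcal G_y$ both contain the nonempty set $\mathcal K_\varepsilon\cap B(x,L)$. So all these clusters coincide. Call this cluster $\mathcal C'$. Lemma 7(b) gives the density bound.

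Choose a centred sphere that lies outside the support of $u$ if $h>h_*$, and on which $u=a+\kappa$ if $h<h_*$. It surrounds $D$. Within distance $1$ of its dilation by $N$, we have $w\le-\min(a,\kappa)/2$. By Lemma 7(a), $\mathcal C'$ cannot cross this dilated sphere. ∎

Fix $\kappa>0$, and let $u_0$ be a minimiser for $J(a+4\kappa)$ centred at $0$. Let $u_s$ be the convolution of $(u_0-s)_+$ with a radial nonincreasing mollifier of radius $s$. Then $u_s\in C_c^\infty$ is radial and nonincreasing, and $I(u_s)\le I(u_0)$. By Fatou's lemma, $\liminf_{s\to0}V_{a+3\kappa}(u_s)\ge1$.

For small $s$, the function $u=u_s(\cdot/(1+\kappa))$ therefore satisfies
$$V_{a+3\kappa}(u)>1,\qquad I(u)\le(1+\kappa)^{d-2}J(a+4\kappa).$$
The cluster given by Lemma 8 then has $|\mathcal C'|=\sum_x\rho_{\mathcal C'}(x)\ge n$ for large $n$.

Let $F_n$ be the event that some cluster contained in $B(0,R_0N)$ has at least $n$ sites. Since $J$ is continuous, we have shown that for each $\delta>0$ there is $R_0$ with
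$$\mathbb P(F_n)\ge e^{-(J(a)+\delta)n^p}\qquad\text{for large }n.\tag{5.1}$$
Translation invariance gives $\mathbb P(F_n)\le|B(0,R_0N)|\,\mathbb P(E_n)$. This proves the lower bound in Theorem 1.

## 6. The upper bound and the shape

**Lemma 9 (solidification).** Let $f,v\in H$ with $|v|\le M$. Suppose that $|\nabla_ev|\le|\nabla_ef|$ outside a finite set $S$ of edges. Then, for every integer $K\ge1$,
$$\mathcal E(A_Kv)\le\mathcal E(f)+CM^2|S|/K.$$

*Proof.* Write $\nabla v=\alpha+\beta$, where $\beta$ is the restriction of $\nabla v$ to $S$. Then $\|\alpha\|_2\le\|\nabla f\|_2$ and $\|\beta\|_1\le2M|S|$.

Averaging commutes with $\nabla$ and contracts both norms. Also $\|\nabla A_Kv\|_\infty\le M/K$, since boxes with neighbouring centres differ only in two faces. Pairing $\nabla A_Kv$ with $A_K\alpha+A_K\beta$ gives
$$\|\nabla A_Kv\|_2^2\le\|\nabla A_Kv\|_2\|\nabla f\|_2+2M^2|S|/K.$$
Now use $xy\le(x^2+y^2)/2$. ∎

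**Proposition 10.** Fix $\Lambda<\infty$. Along a sequence $n\to\infty$, let $\omega\in\Omega_N$ and $f\in H$ be such that the cluster $\mathcal C$ of $0$ in $\{\omega+f\ge h\}$ satisfies
$$n\le|\mathcal C|<\infty,\qquad\operatorname{cap}\mathcal C\le\Lambda N^{d-2}.$$
Suppose that $\limsup\frac12N^{2-d}\mathcal E(f)\le J(a)$. Then, along a subsequence, $\frac12N^{2-d}\mathcal E(f)\to J(a)$, and there are points $z_n$ and a minimiser $u$ such that
$$[\rho_{\mathcal C}]_N(z_n+\cdot)\to\Theta(u-a)\ \text{ in }L^1,\qquad[A_L(\omega+f)]_N(z_n+\cdot)\to\Phi(u)\ \text{ in }L^1_{\rm loc}.$$

*Proof.*

**Step 1: size bounds.** Let $\mathcal C^+=\{\rho_{\mathcal C}>0\}$, the $L$-neighbourhood of $\mathcal C$. If $x\in\mathcal C^+$, then $e_{\mathcal C}(x)\ge1/2$ or $\operatorname{osc}_{B(x,L)}e_{\mathcal C}>1/2$. By (2.1) and (2.2),
$$|\mathcal C^+|\le CN^d,\qquad\#\{\text{rough sites}\}\le CL^{d+1}T^2N^{d-2}\le N^{d-7/4}\tag{6.1}$$
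for large $N$. Since $\mathcal C^+$ is connected and contains $0$, it lies in $B(0,N^{d+1})$. The cluster $\mathcal C$ is long, so Lemma 7 applies to it.

**Step 2: reflection.** We construct $v\in H$, with $|v|\le2T$, such that
$$|\nabla_ev|\le|\nabla_ef|\quad\text{if both ends of }e\text{ are smooth},\tag{6.2}$$
$$\rho_{\mathcal C}(x)\le\Theta(v(x)-a+9\varepsilon)+o(1)\quad\text{for all smooth }x\in\mathcal C^+.\tag{6.3}$$
By Lemma 7(a) and $\Theta(T)\to1$, (6.3) holds at $x$ whenever
$$v(x)-a+9\varepsilon\ge\min\{w(x)+3\varepsilon,T\}.\tag{6.4}$$

If $h>h_*$, then $w=f-a$, and $v=\max\{-T,\min\{f,a+T\}\}$ has these properties.

If $h<h_*$, then $w=f+a$. Define
$$G=\{x:\mathcal C\cap\mathcal K_\varepsilon\cap B(x,L)\ne\emptyset\},\qquad W=\min\{(w-3\varepsilon)_+,T\},$$
$$v=\begin{cases}a-3\varepsilon+W&\text{on }G,\\ a-3\varepsilon-W&\text{off }G.\end{cases}$$
The set $G\subset\mathcal C^+$ is finite and $f$ tends to $0$ at infinity. So $v=-f$ outside a finite set, and $v\in H$.

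Let $x\in\mathcal C^+$ be smooth with $w(x)\ge2\varepsilon$. By Lemma 7(b) and (T1), $x\in G$ if and only if $\mathcal G_x=\mathcal C$. In that case every neighbour $y$ of $x$ also lies in $G$, because $\emptyset\ne\mathcal K_\varepsilon\cap B(y,L)\subset\mathcal G_x$.

Hence, if a smooth $x\in G$ has a neighbour $y\notin G$, then $w(x)<2\varepsilon$ and $w(y)<3\varepsilon$. So $W(x)=W(y)=0$ and $v(x)=v(y)$. On edges that do not cross the boundary of $G$, (6.2) is immediate. This proves (6.2).

For (6.3), suppose first that $x\in G$ or $w(x)<2\varepsilon$. Then $v(x)=a-3\varepsilon+W(x)$, which gives (6.4). Otherwise $\mathcal G_x\ne\mathcal C$, and $\rho_{\mathcal C}(x)=o(1)$ by Lemma 7(b).

**Step 3: solidification.** Put $K=\lceil\sqrt N\rceil$ and $u_n=(A_Kv)^N$. Apply Lemma 9 with $S$ the set of edges having a rough end. By (6.1), the error term is $O(T^2N^{d-9/4})$. So (2.4) gives
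$$I(u_n)\le\tfrac12N^{2-d}\mathcal E(f)+o(1).\tag{6.5}$$
Also $\mathcal E(v)\le CT^2N^{d-7/4}$. By (2.3) and (2.4),
$$\|u_n-[v]_N\|_2^2\le CT^2N^{-3/4}.\tag{6.6}$$
In particular, the set $\{|u_n-[v]_N|>\varepsilon\}$ has measure $o(1)$. Together with (6.1) and (6.3), this yields
$$\int\big([\rho_{\mathcal C}]_N-\Theta(u_n-a+10\varepsilon)\big)_+\to0.$$
Since $\int[\rho_{\mathcal C}]_N=|\mathcal C|/n\ge1$, Lemma 5 applies. It gives the points $z_n$, the minimiser $u$ and the convergence of the density. It also gives $I(u_n)\to J(a)$, so $\frac12N^{2-d}\mathcal E(f)\to J(a)$ by (6.5).

**Step 4: the field.** Along a further subsequence, $f^N(z_n+\cdot)$ converges weakly in $\mathcal D$ and in $L^2_{\rm loc}$ to some $f_\infty$ with $I(f_\infty)\le J(a)$. By (2.3) and (2.4), $[f]_N(z_n+\cdot)$ and $[A_Lf]_N(z_n+\cdot)$ have the same limit in $L^2_{\rm loc}$. By (6.6), $[v]_N(z_n+\cdot)\to u$ in $L^2_{\rm loc}$.

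If $h>h_*$, then $f_\infty=u$ because $T\to\infty$.

If $h<h_*$, the identity $|v-a+3\varepsilon|=W$ gives $|u-a|=(f_\infty+a)_+$. Therefore
$$J(a)=I(u)=\frac1{4d}\int_{\{f_\infty>-a\}}|\nabla f_\infty|^2\le I(f_\infty)\le J(a).$$
So $(f_\infty+a)_-$ has zero gradient, and hence vanishes. Thus $f_\infty=|u-a|-a$.

Finally, the convergence of the density shows that $Nz_n$ is within distance $O(N)$ of $\mathcal C^+\subset B(0,N^{d+1})$. By (T1), $[A_L\omega]_N(z_n+\cdot)\to0$ locally uniformly. ∎

**Proof of Theorems 1 and 2(ii).** By (P2), we can choose $\Lambda$ so that $E_n'=E_n\cap\{\operatorname{cap}\mathcal C^h\le\Lambda N^{d-2}\}$ satisfies
$$\mathbb P(E_n\setminus E_n')\le Ce^{-(J(a)+1)n^p}.$$
For an event $E$, define
$$s_n(E)=\inf\{\tfrac12N^{2-d}\mathcal E(f):\ \omega+f\in E,\ \omega\in\Omega_N,\ f\in H\}.$$
By (G1), $\mathbb P(E)\le e^{-s_n(E)n^p}$ for large $n$. Proposition 10 shows that $\liminf s_n(E_n')\ge J(a)$. With Section 5, this proves Theorem 1.

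Let $E_n''$ be the part of $E_n'$ on which (1.1) fails for every minimiser. Translates of minimisers are minimisers, so Proposition 10 rules out $\liminf s_n(E_n'')\le J(a)$. Hence $\mathbb P(E_n'')\le e^{-(J(a)+c)n^p}$ for large $n$. Dividing by $\mathbb P(E_n)$ proves Theorem 2(ii). ∎

## 7. Capacity in dimension three

In this section $d=3$ and $N$ is the parameter of Theorem 3. It suffices to prove the lower bound for $\mathcal C^h$ and the upper bound for $\overline{\mathcal C^h}$.

### The lower bound

The minimum of $I$ over functions that are at least $1$ on a ball of radius $r$ is $\pi r/3$. Fix $r>3/(2\pi)$ and a small $\kappa>0$. Choose $u$ as in Lemma 8 with
$$D\supset\{|y|\le r\},\qquad I(u)\le(a+3\kappa)^2\pi r/3+\kappa.$$

The resulting cluster $\mathcal C'$ meets $B(x,L)$ whenever $|x|\le rN$, and $\operatorname{cap}\mathcal C'\le CN$. By (2.2), $e_{\mathcal C'}\ge1-\kappa$ at all but $CL^4N=o(N^{3/2})$ of these sites. With $K=\lceil\sqrt N\rceil$, it follows that $(A_Ke_{\mathcal C'})^N\ge1-2\kappa$ on $\{|y|\le r-\kappa\}$. By (2.3) and (2.4),
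$$\operatorname{cap}\mathcal C'\ge\tfrac{2\pi}3(1-2\kappa)^2(r-\kappa)N\ge N$$
if $\kappa$ is small enough. Use translation invariance as in Section 5, then let $\kappa\to0$ and $r\downarrow3/(2\pi)$. This gives the lower bound with rate $a^2/2$.

### Two estimates for the upper bound

Thin parts of a cluster have negligible volume but may carry much of its capacity. To control them we need a form of local uniqueness that survives small perturbations of the level.

Fix $\gamma\in(0,a/2)$. For an integer $\ell$, put $\eta=\ell^{-4}$ and $Q_x=B(x,4\ell)$. Call a set $O$ *defective at $x$* if some component of $O\cap B(x,2\ell)$ of diameter at least $\ell/2$ is not connected to $B(x,\ell)$ in $O\cap Q_x$. By (P1), using $\mathrm{Exist}(\ell)$ and $\mathrm{Unique}(2\ell)$ when $\alpha<h_*$, there is $c_0\in(0,1)$ such that, for large $\ell$,
$$\mathbb P(\{\varphi\ge\alpha\}\text{ is defective at }x)\le e^{-\ell^{c_0}}\qquad\text{if }|\alpha-h_*|\ge\gamma/4.\tag{7.1}$$

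Call $x$ *$(\gamma,\eta)$-bad* for $\omega$ if $\{\omega\ge\lambda\}$ is defective at $x$ for some function $\lambda:Q_x\to\mathbb R$ with $\operatorname{osc}\lambda\le\eta$ and $|\lambda(x)-h_*|\ge\gamma$.

**Lemma 11.** Let $m=\lceil(\log N)^8\rceil$ and $\ell=\lceil(\log m)^b\rceil$, with $b$ a large constant. Let $\Omega_N^*$ be the event that every box $B(x,m)$, $x\in B(0,N^4)$, contains at most $m/3$ sites that are $(\gamma,\eta)$-bad. Then $\mathbb P(\Omega_N^*)\to1$.

*Proof.* We first show that, for some $c>0$ and all large $\ell$,
$$\mathbb P(x\text{ is }(\gamma/2,3\eta)\text{-bad})\le e^{-\ell^c}.\tag{7.2}$$
At a cost of $C\ell^3e^{-c\ell^2}$, assume $|\varphi|\le\ell$ on $Q_x$. The empty and full sets are not defective, so a witness $\lambda$ has $|\lambda(x)|\le\ell+1$. Hence $|\lambda-\alpha|\le4\eta$ on $Q_x$ for one of $O(\ell^5)$ levels $\alpha\in\eta\mathbb Z$ with $|\alpha-h_*|\ge\gamma/4$.

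Fix such an $\alpha$. Let $S=\{y\in Q_x:|\varphi_y-\alpha|\le4\eta\}$ and $k=\lceil\ell^{c_0/2}\rceil$. Given all other values, $\varphi_y$ is Gaussian with variance $1$. So
$$\mathbb P(|S|\ge k)\le(C\ell^3\eta)^k\le e^{-k}.$$

If $|S|<k$, then $\{\varphi\ge\lambda\}=\{\varphi+\psi\ge\alpha\}$ on $Q_x$ for some $\psi$ that is supported on $S$ and takes values in $\{0,\pm5\eta\}$. There are at most $(C\ell^3)^k$ functions of this form on fewer than $k$ sites of $Q_x$, and each has $\mathcal E(\psi)\le1$. By the Cameron–Martin formula and Cauchy–Schwarz,
$$\mathbb P(\varphi+\psi\in E)\le e^{\mathcal E(\psi)/2}\,\mathbb P(E)^{1/2}$$
for every event $E$. A union bound and (7.1) prove (7.2).

Take $b>1/c$. With probability at least $1/2$, the box $B(x,m)$ has no $(\gamma/2,3\eta)$-bad site. Let $\omega$ have this property, and let $\mathcal E(f)\le m^{1/4}$. A site $y\in B(x,m)$ can be $(\gamma,\eta)$-bad for $\omega+f$ only if $|f|>\eta$ somewhere in $Q_y$. By (2.1), there are at most $C\ell^3\eta^{-6}m^{3/4}\le m/3$ such sites.

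By (G1), the condition at $x$ fails with probability at most $e^{-m^{1/4}/2}\le e^{-(\log N)^2/2}$. Now sum over $x$. ∎

We also need a capacity bound. If $Z$ consists of at most one site from each sphere $\{|y-x|_\infty=j\}$, $1\le j\le r$, with $r\geq2$, then $\max_{y\in Z}\sum_{y'\in Z}g(y,y')\le C\log r$. Hence
$$\operatorname{cap}Z\ge c|Z|/\log r.\tag{7.3}$$

The next lemma is a Beurling-type estimate; compare [La, Chapter 2]. A set is *$*$-connected* if it is connected under sup-norm adjacency.

**Lemma 12.** Let $\Gamma$ be finite and $*$-connected, with diameter at least $cN$. For every $x\in\Gamma$,
$$\mu_\Gamma(B(x,4m))\le Cm\,(\log m/\log N)^{c}.$$

*Proof.* For $2\le r\le cN/2$, choose $Z\subset\Gamma$ with one site on each of the first $r$ spheres around $x$. Then $e_Z\ge c\operatorname{cap}Z/r$ on $B(x,2r)$, while $e_Z\le C\operatorname{cap}Z/(Mr)$ outside $B(x,Mr)$. Fix a large integer $M$. By (7.3), a walk started in $B(x,2r)$ hits $\Gamma$ before leaving $B(x,Mr)$ with probability at least $c/\log r$.

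Apply this successively at the radii $r=M^k\in[8m,cN/2]$. A walk started in $B(x,8m+1)$ then misses $\Gamma$ with probability at most
$$\prod_k(1-c/k)\le C(\log m/\log N)^c.$$

Let $X$ be the walk, $\tau$ its exit time from $U=B(x,8m)$, and $g_U$ its Green function killed at $\tau$. The strong Markov property gives
$$\sum_yg_U(x,y)\mu_\Gamma(y)=E_x[1-e_\Gamma(X_\tau)].$$
Since $g_U(x,y)\ge c/m$ on $B(x,4m)$, the lemma follows. ∎

### The upper bound

Fix $\Lambda$. Let $\omega\in\Omega_N^*$ and $\mathcal E(f)\le a^2N$. Suppose that the cluster $\mathcal C$ of $0$ in $O=\{\omega+f\ge h\}$ is finite, with $N\le\operatorname{cap}\overline{\mathcal C}\le\Lambda N$. We prove that, uniformly,
$$\mathcal E(f)\ge(a-2\gamma)^2(1-o(1))N.\tag{7.4}$$
Given (7.4), Theorem 3 follows from (G1) and (P2), by taking $\Lambda$ large and letting $\gamma\to0$.

Let $\Gamma$ be the exterior vertex boundary of the $\ell$-neighbourhood of $\mathcal C$. It is $*$-connected [DP, Lemma 2.1]. It surrounds $\overline{\mathcal C}$, so $\operatorname{cap}\Gamma\ge N$ and $\operatorname{diam}\Gamma\ge cN$. By (2.1), $|\mathcal C|\le CN^3$, so $\Gamma\subset B(0,N^4)$.

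Each $y\in\Gamma$ is at distance $\ell+1$ from $\mathcal C$, so $O$ is defective at $y$. Put $f_1=\operatorname{sgn}(h-h_*)f$. Taking $\lambda=h-f$, we see that every $y\in\Gamma$ which is not $(\gamma,\eta)$-bad for $\omega$ satisfies
$$\operatorname{osc}_{Q_y}f>\eta\qquad\text{or}\qquad f_1(y)>a-\gamma.\tag{7.5}$$

Let $\Gamma'=\{x\in\Gamma:A_{2m}f_1(x)<a-2\gamma\}$. We claim that, for $x\in\Gamma'$, the energy of $f$ in $B(x,2m)$ is at least $cm\ell^{-10}$.

Choose one site of $\Gamma$ on each of the first $m$ spheres around $x$. At most $m/3$ of them are bad. So one of the two alternatives in (7.5) holds on a set $Z$ of at least $m/3$ of them.

- In the first case, each $Q_y$ with $y\in Z$ carries energy at least $c\eta^2/\ell$. Each edge lies in at most $C\ell$ of these boxes. The total is at least $cm\ell^{-10}$.
- In the second case, take a $C/m$-Lipschitz cutoff $\chi$ equal to $1$ on $B(x,m)$ and supported in $B(x,2m-1)$. The function $\chi\cdot(f_1-A_{2m}f_1(x))$ is at least $\gamma$ on $Z$. By (7.3), its energy is at least $c\gamma^2m/\log m$. By Poincaré's inequality, its energy is at most $C$ times that of $f$ in $B(x,2m)$.

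This proves the claim.

Take a maximal subset of $\Gamma'$ with mutual distances greater than $4m$. By the claim it has at most $CN\ell^{10}/m$ sites, and the boxes of radius $4m$ around them cover $\Gamma'$. Since $\ell$ grows like a power of $\log\log N$, Lemma 12 gives
$$\mu_\Gamma(\Gamma')\le CN\ell^{10}(\log m/\log N)^c=o(N).$$
Removing sites from a set increases the escape probabilities of the remaining sites. Hence
$$\operatorname{cap}(\Gamma\setminus\Gamma')\ge\operatorname{cap}\Gamma-\mu_\Gamma(\Gamma')\ge(1-o(1))N.$$
On $\Gamma\setminus\Gamma'$ we have $A_{2m}f_1\ge a-2\gamma$, and $\mathcal E(A_{2m}f_1)\le\mathcal E(f)$. This proves (7.4) and Theorem 3. ∎

## 8. The torus

**Comparison with $\mathbb Z^d$.** Let $p_t$ be the kernel of the rate-one walk on $\mathbb Z^d$. The zero-average field, with law $\mathbb P_R$, has covariance
$$g_R(0,x)=\int_0^\infty\Big(\sum_{k\in\mathbb Z^d}p_t(x+Rk)-R^{-d}\Big)dt.$$
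Let $|x|_\infty\le R/2$. For $t\le R^2$, standard heat kernel bounds show that the terms with $k\ne0$ sum to $O(R^{-d})$. For $t\ge R^2$, the integrand is $O(R^{-d}e^{-ct/R^2})$ and $p_t(x)\le Ct^{-d/2}$. Thus
$$g_R(0,x)=g(0,x)+O(R^{2-d}).$$

Let $\ell=\lceil(\log R)^b\rceil$ with $b$ large, and fix $\beta\in(0,1)$. Let $F$ and $F'$ each depend on the field in a box of radius $10\ell$, with the two boxes at distance at least $R^\beta$. Then, uniformly,
$$\begin{aligned}\mathbb P_R(F)&=(1+o(1))\,\mathbb P(F)+O(R^{-10d}),\\ \mathbb P_R(F\cap F')&=(1+o(1))\,\mathbb P(F)\mathbb P(F')+O(R^{-10d}).\end{aligned}\tag{8.1}$$

To see this, compare the covariance matrices of the two sides. They have size $O(\ell^d)$ and their entries differ by $O(R^{-\beta})$. The matrices formed from $g$ have eigenvalues at least $1/2$. So the Gaussian densities have ratio $1+o(1)$ wherever all coordinates are at most $\log R$ in absolute value. The complement of that region has probability $O(e^{-c\log^2R})$ under both laws.

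**Proof of Theorem 4.** By (P1) and (8.1), the following hold with probability tending to $1$.

- If $h>h_*$, no cluster has diameter at least $\ell$.
- If $h<h_*$, the events $\mathrm{Exist}(\ell)$ and $\mathrm{Unique}(2\ell)$ hold around every site. Then exactly one cluster has diameter at least $\ell$. It meets every box of radius $\ell$, so it is the largest cluster.

In both cases $M_R$ is the largest size of a cluster of diameter less than $\ell$.

Fix $\delta\in(0,1)$ and put $n_\pm=\lceil((1\pm\delta)d\log R/J(a))^{1/p}\rceil$. By Theorem 1, $R^d\,\mathbb P(E_{n_+})\to0$. A union bound and (8.1) give $\mathbb P_R(M_R\ge n_+)\to0$.

By (5.1), we can choose $R_0$ so that $\mathbb P(F_{n_-})\ge R^{-d(1-\delta/2)}$. This event depends on a box of radius $O((\log R)^{1/(d-2)})=o(\ell)$. Take $\beta=\delta/4$, and place order $R^{d(1-\beta)}$ translates of this box on the torus, with centres at mutual distance at least $2R^\beta$. Let $Y$ count the translates on which the event occurs.

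By (8.1), $\mathbb E_RY\ge cR^{d\delta/4}\to\infty$ and $\mathbb E_RY^2=(1+o(1))(\mathbb E_RY)^2$. Hence $\mathbb P_R(M_R\ge n_-)\to1$. Letting $\delta\to0$ completes the proof. ∎
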